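\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{openquestion}[theorem]{Open question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Poisson--Dirichlet interfaces for percolation on random triangulations of high genus}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study site percolation on a uniform triangulation whose genus is proportional to its size. There is an explicit $p_c<1/2$ such that a giant black cluster exists exactly when $p>p_c$, and it is then unique. For $p_c<p<1-p_c$ both colours have a giant cluster. We prove that in this whole phase the longest interfaces are macroscopic, we compute their total length, and we show that their normalized lengths converge to the Poisson--Dirichlet distribution with parameter $1$. The main step is to exhibit many short handles in the surface and to show that each of them acts on the interfaces like a uniform random transposition.
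\end{abstract}

\section{Introduction}

\paragraph{Random triangulations of high genus.}
Let $T_{n,g}$ be uniform among the rooted triangulations of genus $g$ with $2n$ faces. Throughout the paper $n\to\infty$ and $g=g_n$ satisfies $g/n\to\theta\in(0,\frac12)$. Budzinski and Louf \cite{BL21} proved that $T_{n,g}$ converges locally to one of the planar stochastic hyperbolic triangulations of \cite{Cur16,Bud18}. Much of the global geometry has been described since: the diameter and an isoperimetric inequality in \cite{BCL23}, typical distances in \cite{Lio26}, and large expander subgraphs in \cite{LL26}. Here we consider percolation on these surfaces. Each vertex is coloured black with probability $p\in(0,1)$ and white otherwise, independently. The two colours are separated by disjoint closed curves, called \emph{interfaces}. The length of an interface is the number of edges it crosses.

\paragraph{Statistics of long loops.}
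It is predicted that in a wide range of loop models the lengths of the loops that occupy a positive fraction of the volume follow a Poisson--Dirichlet law (see \cite{GUW11,GLU12,NCSOS13}). The prediction rests on the following Markov kernel $K$ on the set $\Omega$ of sequences $x_1\ge x_2\ge\dots\ge0$ with sum $1$. Pick two independent indices with law $(x_i)$. If they differ, merge the two parts. If they agree, split that part at a uniform point. Then reorder.

\begin{theorem}[Diaconis, Mayer-Wolf, Zeitouni and Zerner \cite{DMZZ04}]\label{thm:DMZZ}
The Poisson--Dirichlet distribution $\mathrm{PD}(1)$ is the only $K$-invariant probability measure on $\Omega$.
\end{theorem}

A local change of a loop configuration splits or merges loops at a place where two strands meet. The difficulty in applying Theorem~\ref{thm:DMZZ} is to show that two such strands sit at independent uniform positions along the loops. Schramm \cite{Sch05} obtained the Poisson--Dirichlet limit for random transpositions, where there is no geometry. For surfaces, it is known for the vertex degrees of random gluings of polygons with unconstrained genus \cite{Gam06,BCP19}, and, with parameter $\frac12$, for random multicurves when the length and then the genus tend to infinity \cite{DL22}. To our knowledge the case of loop models on $T_{n,g}$ was open.

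\paragraph{Main results.}
We prove the prediction for percolation interfaces on $T_{n,g}$. Three features of the model have to be dealt with.
\begin{itemize}
\item A random gluing of $2n$ triangles has genus $g$ with probability $e^{-\Theta(n\log n)}$, so results on unconstrained gluings do not transfer.
\item The local limit is a one-ended planar graph. Exchanging two distant edges, as one would in a random regular graph, changes the genus.
\item A bounded number of splits and merges does not detect loops whose length is large but $o(n)$. These must be excluded separately.
\end{itemize}
Let $p_c=p_c(\theta)\in(0,\frac12)$ be the unique solution of
\begin{equation}\label{eq:pc}
1-2\theta=\frac{6h}{(1+8h)(1-2p_c)}\log\frac{1-p_c}{p_c},\qquad\text{where } h=p_c(1-p_c).
\end{equation}
This is the equation of \cite{BL21} for the parameter $h$ of the local limit, written with $\sqrt{1-4h}=1-2p_c$. Denote by $\ell_1\ge\ell_2\ge\cdots$ the lengths of the interfaces of $T_{n,g}$, followed by zeros. Probabilities refer to the joint choice of the triangulation and its colours.

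\begin{theorem}\label{thm:main}
Let $p_c<p<1-p_c$ and set
\begin{equation}\label{eq:m}
m=\frac{2\,\big(p(1-p)-h\big)}{\sqrt{(1+8h)(1-4h)}}.
\end{equation}
Then, for the product topology,
\[
\frac{1}{3mn}\,(\ell_1,\ell_2,\dots)\xrightarrow[n\to\infty]{\mathrm{(d)}}\mathrm{PD}(1).
\]
Moreover, if $r_n\to\infty$ and $s_n=o(n)$, the interfaces with length in $[r_n,s_n]$ have total length $o(n)$ in probability. For every other value of $p$ we have $\ell_1/n\to0$ in probability.
\end{theorem}

Since $T_{n,g}$ has $3n$ edges, $m$ is the proportion of edges crossed by macroscopic interfaces. The same method gives the phase transition for clusters.

\begin{theorem}\label{thm:giant}
For every $p\in(0,1)$, the proportion of vertices in the largest black cluster of $T_{n,g}$ converges in probability to a constant $\vartheta(p)$, and the second largest black cluster has $o(n)$ vertices in probability. We have $\vartheta(p)>0$ if and only if $p>p_c$.
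\end{theorem}

\begin{corollary}\label{cor:main}
Let $p_c<p<1-p_c$. Two independent uniform edges of $T_{n,g}$ are crossed by the same interface with probability tending to $m^2/2$. Moreover $\EE[\ell_1]/(3mn)$ tends to the Golomb--Dickman constant $0.6243\ldots$
\end{corollary}

\begin{remark}
The threshold for infinite hyperbolic triangulations was computed by Ray \cite{Ray14} in the loopless half-planar setting, with the peeling method of Angel \cite{Ang03}. Proposition~\ref{prop:threshold} adapts that computation. Statements like Theorem~\ref{thm:giant} are known for bond percolation on expanders, by sprinkling \cite{ABS04,ABS23}. Sprinkling does not apply to interfaces, whose lengths are not monotone in the colouring.

We count short handles by cutting them open, a technique used for hyperbolic surfaces by Mirzakhani and Petri \cite{MP19} and for maps by Louf \cite{Lou22}. Many short curves may wind around one handle, so one has to restrict the count to special curves, as Budd and Lions \cite{BLi25} do with tight geodesics. In our case the colouring makes this selection.
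\end{remark}

\paragraph{Open questions and conjecture.}
Our arguments give no rate of convergence, and they leave the following questions open.

\begin{openquestion}
Does Theorem~\ref{thm:main} hold conditionally on the triangulation? At $p=\frac12$, does it hold with another normalization when $1\ll g\ll n$?
\end{openquestion}

\begin{conjecture}
At $p=p_c$ the largest black cluster of $T_{n,g}$ has size of order $n^{2/3}$.
\end{conjecture}

\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} contains the definitions and the results we quote. Section~\ref{sec:limit} treats percolation on the local limit, and Section~\ref{sec:estimates} gives three counting estimates. In Section~\ref{sec:handles} we couple the coloured surfaces of genus $g$ and $g-1$ in two ways. The main results are deduced in Section~\ref{sec:proofs}.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

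\subsection{Random triangulations}

\paragraph{Triangulations and discs.}
A \emph{triangulation} is a connected oriented surface obtained by gluing triangles along their sides. Loops and multiple edges are allowed. A \emph{dart} is an oriented edge, and a triangulation is rooted by marking a dart. Let $\tau(n,g)$ be the number of rooted triangulations of genus $g$ with $2n$ triangles, with $\tau(0,0)=1$. They have $6n$ darts and $n+2-2g$ vertices. As the sequence $g_n$ is arbitrary, what we prove for $(n,g)$ also holds for $(n,g-1)$ and for $(n+k,g)$ with $k$ fixed. We write w.h.p.\ for ``with probability tending to $1$''. Constants may depend on $\theta$ and $p$.

A \emph{disc} $t$ is a finite triangulation of a polygon with simple boundary, with a marked dart. A single edge with distinct endpoints counts as a disc of perimeter $2$. We write $v(t)$ for the total number of vertices of $t$. We say that $t$ \emph{occurs} at a dart $d$ of $T$ if it embeds injectively in $T$, preserving orientation, with its marked dart sent to $d$. If $d$ is the root we write $t\subset T$, and the rest of $T$ is called the \emph{hole}.

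\paragraph{The local limit and enumeration.}
With $h$ as in \eqref{eq:pc}, put
\[
\lambda=\frac{h}{(1+8h)^{3/2}},\qquad \beta=8+\frac1h,\qquad H(k)=\sum_{j=0}^{k-1}\binom{2j}{j}h^j,\qquad C_k=\lambda^{-1}\beta^{k-1}H(k).
\]
We set $H(k)=0$ for $k\le0$. The function $H$ increases from $H(1)=1$ to $H(\infty)=(1-4h)^{-1/2}$.

\begin{theorem}[\cite{BL21}, Theorems 1 and 3 and Lemma 26; concavity from \cite{BCL23}]\label{thm:BL}\leavevmode
\begin{enumerate}
\item[(i)] $T_{n,g}$ converges in distribution, for the local topology, to a locally finite one-ended planar triangulation $\TT$. For each disc $t$ of perimeter $k$,
\[
\PP(t\subset\TT)=C_k\lambda^{v(t)}.
\]
\item[(ii)] We have $\tau(n-1,\gamma)/\tau(n,\gamma)=\lambda(\gamma/n)+o(1)$, uniformly for $\gamma/n$ in compact subsets of $[0,\frac12)$. The function $\lambda(\cdot)$ is positive and continuous, with $\lambda(\theta)=\lambda$ and $\lambda(0)=\lambda_c:=1/(12\sqrt3)>\lambda$.
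\item[(iii)] We have $\tau(n,\gamma)=n^{2\gamma}\exp\big(nf(\frac\gamma n\wedge\frac12)+o(n)\big)$, uniformly for $0\le\gamma\le\frac{n+1}2$. The function $f$ is continuous and concave on $[0,\frac12]$, with $f(0)=-\log\lambda_c$.
\end{enumerate}
\end{theorem}

We also use the recursion of Goulden and Jackson \cite{GJ08}: for $n\ge2$ and $g\ge 0$,
\begin{equation}\label{eq:GJ}
\begin{split}
(n+1)\tau(n,g)={}&4n(3n-2)(3n-4)\,\tau(n-2,g-1)+4(3n-1)\,\tau(n-1,g)\\
&+4\sum_{i+j=n-2}\ \sum_{\gamma=0}^{g}(3i+2)(3j+2)\,\tau(i,\gamma)\,\tau(j,g-\gamma).
\end{split}
\end{equation}

\subsection{Percolation and peeling}

\paragraph{Interfaces.}
From now on triangulations are coloured and occurrences respect colours, unless we say otherwise. Let $\omega(t)$ be the product over the vertices of $t$ of $p$ (black) or $1-p$ (white). Then
\begin{equation}\label{eq:disc}
\PP(t\subset\TT)=C_k\lambda^{v(t)}\omega(t).
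\end{equation}
An edge is \emph{mixed} if its endpoints have different colours. We identify it with its dart from black to white. Each triangle has zero or two mixed sides, and joining these sides produces the interfaces. We orient them with black on the left, and write $\sigma e$ for the mixed edge that follows $e$. The black vertices along one interface belong to one cluster. A \emph{strand} is a piece of an interface. The \emph{arm} from a mixed boundary edge of a region is the sequence of triangles met when following the interface from that edge out of the region, whether forwards or backwards.

A \emph{switch} is an edge whose endpoints have one colour, while the third vertices of both adjacent triangles have the other colour. These two triangles are distinct and both are crossed by interfaces. A triangle is adjacent to at most one switch.

A function of a rooted coloured triangulation is \emph{local} if it depends only on a ball of fixed radius around the root.

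\paragraph{Peeling.}
Suppose that $t\subset\TT$ has perimeter $k$. To \emph{peel} a boundary edge is to add to $t$ the triangle behind it, together with the finite region that this triangle may cut off. The possible \emph{steps}, and their weights $\pi$, are as follows.
\begin{itemize}
\item The third vertex is new, and the perimeter becomes $k+1$. The weight is $\alpha p$ if this vertex is black and $\alpha(1-p)$ if it is white, where $\alpha=\lambda\beta=(1+8h)^{-1/2}$.
\item The third vertex is on the boundary, $i\ge0$ edges to the left or to the right, and the enclosed $(i+1)$-gon has a given coloured filling. The perimeter becomes $k-i$. The weight of this \emph{jump} is $\beta^{-i}$ times the product of $\lambda p$ or $\lambda(1-p)$ over the inner vertices of the filling.
\end{itemize}
By \eqref{eq:disc}, a step leading to perimeter $k'$ has conditional probability $\pi(\text{step})H(k')/H(k)$. These probabilities sum to $1$, and letting $k\to\infty$ shows that $\pi$ is a probability measure.

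For independent steps of law $\pi$, the function $H$ of the perimeter, stopped when the perimeter is no longer positive, is a bounded martingale. Hence the perimeter stays positive with probability $H(k)/H(\infty)$. The steps of any peeling exploration are therefore distributed as independent steps conditioned on this event (compare \cite{Cur16}). In particular,
\begin{equation}\label{eq:ac}
\text{the law of the sequence of steps is at most } H(\infty)\,\pi^{\otimes\mathbb N}.
\end{equation}

Recall the ballot theorem: an integer-valued random walk started at $0$, with steps at most $1$ and mean $\delta$, stays nonnegative forever with probability $\delta_+/\PP(\text{step}=1)$. With $k=1$ it shows that the mean change of perimeter under $\pi$ is $\alpha/H(\infty)=\alpha(1-2p_c)$. By symmetry, the jumps on each side contribute $-\alpha p_c$ to this mean.

When the peeled edge is mixed, let $\xi$ equal $1$ for a new black vertex, $-i$ for a jump on the side of the black endpoint, and $0$ otherwise. Define $\zeta$ likewise for white. Then
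\begin{equation}\label{eq:drift}
\EE_\pi[\xi]=\alpha(p-p_c),\qquad \EE_\pi[\zeta]=\alpha(1-p-p_c).
\end{equation}
We call the partial sums of $\xi$ and $\zeta$ the \emph{black walk} and the \emph{white walk}.

\section{Percolation on the local limit}\label{sec:limit}

\subsection{Infinite interfaces}

\begin{proposition}\label{prop:threshold}
The root edge of $\TT$ lies on an infinite interface with probability $m$ if $p_c<p<1-p_c$, and with probability $0$ otherwise. The root vertex lies in an infinite black cluster with positive probability if and only if $p>p_c$.
\end{proposition}

\begin{proof}
The root edge is mixed with probability $2p(1-p)C_2\lambda^2=2p(1-p)\alpha H(2)$. On this event, peel along its interface. While both walks are nonnegative, the boundary consists of a black arc and a white arc, and each step extends the interface by one triangle. If one walk becomes negative, the interface enters a finite region whose only other mixed boundary edge is the root edge, so it closes.

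No step moves both walks, so under $\pi^{\otimes\mathbb N}$ they are independent when run in continuous time. By \eqref{eq:drift} and the ballot theorem, the required probability is
\[
2p(1-p)\alpha H(2)\cdot\frac{H(\infty)}{H(2)}\cdot\frac{(p-p_c)_+}{p}\cdot\frac{(1-p-p_c)_+}{1-p}.
\]
This gives \eqref{eq:m}, since $(p-p_c)(1-p-p_c)=p(1-p)-h$.

An infinite interface borders an infinite black cluster. By monotonicity the root vertex is in such a cluster with positive probability for all $p>p_c$.

Now let $p\le p_c$. Since $\TT$ is a limit of uniformly rooted maps, a property that holds almost surely at the root holds almost surely at every dart. An infinite cluster contains an edge that is not a loop, so we may assume that the root is not a loop. Peel the mixed edge at the right end of the black boundary arc, or any edge if the boundary is all black, until the boundary is all white. The black boundary vertices always form one arc. As long as their number is positive, it is at most $2$ plus the walk that records new black vertices and jumps to the left. This walk has nonpositive mean. By \eqref{eq:ac} the procedure stops almost surely, and the cluster is finite.
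\end{proof}

\emph{Until the end of Section~\ref{sec:dust} we assume $p_c<p<1-p_c$.}

A mixed boundary edge has an \emph{$M$-buffer} if the $M$ consecutive boundary vertices starting at its black endpoint are black, and the $M$ starting at its white endpoint are white. The buffer is the set of these $2M$ vertices. A \emph{funnel} on a mixed edge is what one obtains by following its interface through $M$ steps with a new black vertex and then $M$ steps with a new white vertex. The new vertices form an $M$-buffer for the last edge.

\begin{lemma}\label{lem:arms}
There are numbers $\eps_M>0$ tending to $0$ with the following property. Let $t$ be a disc with $j$ mixed boundary edges that have disjoint $M$-buffers. Given $t\subset\TT$, with probability at least $1-j\eps_M$ the $j$ arms are infinite, stay in the hole, are pairwise vertex-disjoint, and each of them meets $t$ only in its own buffer.
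\end{lemma}

\begin{proof}
Let $\eps_M$ be $H(\infty)$ times the probability under $\pi^{\otimes\mathbb N}$ that one of the two walks ever takes a value at most $-M$. It tends to $0$ by \eqref{eq:drift}. Explore the arms one after the other, for $s$ steps each. As long as its two walks stay above $-M$, an arm touches only its buffer and vertices that it has itself discovered, and it leaves the other buffers on the boundary. By \eqref{eq:ac}, the conclusion holds for the first $s$ triangles of the arms with probability at least $1-j\eps_M$. Let $s\to\infty$.
\end{proof}

\subsection{Averages along interfaces}

The next lemma is a form of the ergodicity of $\TT$. We include a proof, which uses two holes as in \cite{BL21}.

\begin{lemma}\label{lem:lln}
For every bounded local function $F$, the average of $F(T_{n,g},d)$ over all darts $d$ converges in probability to $\EE[F(\TT)]$.
\end{lemma}

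\begin{proof}
Let $(\TT_1,\TT_2)$ be a subsequential local limit of the uncoloured triangulation seen from two independent uniform darts. Balls of fixed radius around these darts are w.h.p.\ disjoint. It therefore suffices to show that $\TT_1$ and $\TT_2$ are independent.

Fix an uncoloured disc $t'$. An occurrence of a disc $t$ can be replaced by any disc with the same perimeter $k$ and the same number $v$ of vertices, without changing $n$ or $g$. So $\PP(t'\subset\TT_2\mid t\subset\TT_1)$ is a function $u(k,v)$. Along a peeling exploration of $\TT_1$ started from $t$, it is a bounded martingale. Its limit is unchanged by finite permutations of the steps, so it is constant by \eqref{eq:ac} and the Hewitt--Savage law. Thus the martingale is constant. Considering a new vertex and a jump with $i=0$, we get $u(k+1,v+1)=u(k,v+1)=u(k,v)$. Hence $u$ is constant.
\end{proof}

Let $I$ be the event that the root dart goes from black to white and its interface is infinite. Write $\PP^\infty$ and $\EE^\infty$ for the law of $\TT$ given $I$ and its expectation. This law is invariant under moving the root by $\sigma$, because $\sigma$ is a permutation in $T_{n,g}$.

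\begin{proposition}\label{prop:ergodic}
The law $\PP^\infty$ is ergodic for $\sigma$.
\end{proposition}

\begin{proof}
Fix a bounded local function $F$ and a real number $z$. For an infinite forward arm, let $Z$ be the limit superior of the averages of $F$ along it. By local finiteness, $Z$ is not affected by a finite change of the map or of the colours that preserves the tail of the arm. It is enough to prove that $Z$ is almost surely constant on $I$.

First condition on a disc whose boundary has one arc of $b\ge1$ black vertices and one arc of $w\ge1$ white vertices. The probability that the forward arm stays in the hole forever and has $Z\le z$ is a function $u(b,w)$. Extend $u$ by $0$ to $\mathbb Z^2$. Under $\pi^{\otimes\mathbb N}$, the limit superior of $u$ along the pair of walks started from $(b,w)$ is a constant $\kappa$, by the Hewitt--Savage law. Conditioning on the first step shows that $\kappa$ does not depend on $(b,w)$. Along the exploration of the arm, $u$ is a bounded martingale, so
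\begin{equation}\label{eq:kappa}
u(b,w)=\kappa\,\PP(\text{the arm stays in the hole forever}\mid b,w).
\end{equation}

Now condition on $t\subset\TT$, for any disc $t$ whose root goes from black to white. Repeatedly peel the boundary edge through which the root interface, followed forwards, first leaves the explored disc. Stop when the interface closes or when this edge has an $M$-buffer. At any time the next $2M$ steps build a funnel with probability bounded below, so we stop almost surely.

Suppose that we stop with a buffer. Except with probability $\eps_M$, the arm is infinite and meets the explored disc only in the buffer. Recolouring the rest of the boundary black then changes neither the arm nor $Z$. By \eqref{eq:kappa}, the conditional probability of $I\cap\{Z\le z\}$ is $\kappa+O(\eps_M)$, and that of $I$ is $1-O(\eps_M)$. Letting $M\to\infty$,
\[
\PP(I,\,Z\le z\mid t\subset\TT)=\kappa\,\PP(I\mid t\subset\TT).
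\]
As $t$ is arbitrary, $\mathbf 1_{Z\le z}=\kappa$ almost surely on $I$.
\end{proof}

By Proposition~\ref{prop:threshold} and Lemma~\ref{lem:lln}, we can choose $R_n\to\infty$ so slowly that the following holds in both $T_{n,g}$ and $T_{n,g-1}$. Call an interface \emph{long} if its length exceeds $R_n$, and let $\LL$ be the set of \emph{long edges}, those crossed by long interfaces. Then
\begin{equation}\label{eq:long}
|\LL|/3n\xrightarrow[n\to\infty]{(\PP)}m.
\end{equation}
For $R$ large and fixed, $\LL$ differs by a small proportion of the edges from the locally defined set of edges on interfaces longer than $R$. Hence the average over $\LL$ of a bounded local function $F$ tends to $\EE^\infty[F]$. Proposition~\ref{prop:ergodic} and the ergodic theorem now give
\begin{equation}\label{eq:equi}
\lim_{s\to\infty}\limsup_{n\to\infty}\ \EE\Bigg[\frac1n\sum_{e\in\LL}\bigg|\frac1s\sum_{j=0}^{s-1}F(\sigma^{-j}e)-\EE^\infty[F]\bigg|\Bigg]=0.
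\end{equation}

\section{Estimates on the number of triangulations}\label{sec:estimates}

Colours play no role in this section. By \eqref{eq:GJ} we have $\tau(n,\gamma)\ge n^2\tau(n-2,\gamma-1)$. With Theorem~\ref{thm:BL}(ii), this gives a constant $C$ such that, for $n$ large,
\begin{equation}\label{eq:crude}
\tau(n,g-\gamma)\le (C/n^2)^\gamma\,\tau(n,g),\qquad 0\le\gamma\le g.
\end{equation}
The same constant works for all $g/n$ in a neighbourhood of $\theta$.

\subsection{Separating cycles and the genus ratio}

The first estimate is a variant of the first moment bound of \cite{BCL23}.

\begin{lemma}\label{lem:tail}
We have
\[
\lim_{a\to\infty}\limsup_{n\to\infty}\sum_{a\le i\le n/2}\ \sum_{\gamma=0}^g\frac{i\,\tau(i,\gamma)\,\tau(n-i,g-\gamma)}{\tau(n,g)}=0.
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$ with $\lambda<\lambda_ce^{-3\eta}$, and let $\eps>0$ be small. For $i\le\eps n$, \eqref{eq:crude} and Theorem~\ref{thm:BL}(ii) give
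\[
\tau(n-i,g-\gamma)\le(4C/n^2)^\gamma\,(\lambda_ce^{-3\eta})^i\,\tau(n,g).
\]
Choose $\eps$ so small that $f(x\wedge\frac12)+x\log(4C\eps^2)\le f(0)+\eta$ for all $x\ge0$. By Theorem~\ref{thm:BL}(iii), each term with $a\le i\le\eps n$ is at most $ie^{-\eta i}$ once $a$ is large. At most $i+1$ values of $\gamma$ contribute, so these terms have a small sum.

For $\eps n\le i\le n/2$, Theorem~\ref{thm:BL}(iii) and the concavity of $f$ bound each term by
\[
(i/n)^{2\gamma}(1-i/n)^{2(g-\gamma)}e^{o(n)}\le(1-\eps)^{2g}e^{o(n)},
\]
which is exponentially small.
\end{proof}

\begin{corollary}\label{cor:neck}
Fix $k$. Consider the event that the root of $T_{n,g}$ lies on the smaller side of a separating simple cycle of length $k$, and that this side has at least $r$ vertices. Its probability tends to $0$ when $n\to\infty$ and then $r\to\infty$.
\end{corollary}

\begin{proof}
Sides are compared by their number of triangles. Cut along the cycle and close each side with $k$ triangles around a new vertex. This gives two triangulations, rooted on the cycle, with $2i$ and $2(n+k-i)$ triangles, where $r-2\le i\le(n+k)/2$. There are at most $6i$ positions for the original root. Apply Lemma~\ref{lem:tail} to $(n+k,g)$, and note that $\tau(n+k,g)/\tau(n,g)$ is bounded.
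\end{proof}

\begin{proposition}\label{prop:ratio}
The ratio $n^2\tau(n,g-1)/\tau(n,g)$ converges to a constant $\rho=\rho(\theta)>0$.
\end{proposition}

\begin{proof}
Let $G(x)=12x+24x^2\sum_{i\ge0}(3i+2)\tau(i,0)x^i$. Divide \eqref{eq:GJ} by $n\tau(n,g)$. In the double sum, the terms where $i$ and $j$ are both large are negligible by Lemma~\ref{lem:tail}. The terms where the bounded piece has positive genus are negligible by \eqref{eq:crude}. Theorem~\ref{thm:BL}(ii) then yields
\[
36\lambda^2\,\frac{n^2\tau(n,g-1)}{\tau(n,g)}\longrightarrow1-G(\lambda).
\]
The same division in genus $0$ and Fatou's lemma give $G(\lambda_c)\le1$. Hence $G(\lambda)<1$.
\end{proof}

\subsection{The genus of small subgraphs}

A connected subgraph of the dual of $T_{n,g}$ inherits a cyclic order of the edges at each vertex. By its faces and its genus we mean those of the map so defined.

\begin{lemma}\label{lem:small}
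For each $\eta>0$ there is $\eps>0$ such that, w.h.p., every connected subgraph of the dual of $T_{n,g}$ with $\ell\le\eps n$ vertices has genus at most $\eta\ell$.
\end{lemma}

\begin{proof}
Take such a subgraph, of genus $\gamma\ge1$. Deleting an edge between two distinct faces preserves connectivity and genus, so we may assume that there is one face. Gluing the $\ell$ triangles along the edges of the subgraph gives a surface $U$ of genus $\gamma$. It has no inner vertex and a single boundary, made of $k=\ell+2-4\gamma\ge1$ sides, one of which we mark. The surface $U$ is obtained from a triangulated $(\ell+2)$-gon without inner vertices by gluing $2\gamma$ pairs of sides. So there are at most $C^\ell\ell^{2\gamma}$ possibilities for $U$, for some constant $C$.

Replace $U$ by a fixed triangulation of the $k$-gon with $2\gamma$ inner vertices, keeping all the gluings of the boundary sides. This polygon has $\ell$ triangles. The result is thus a rooted triangulation with $2n$ triangles and genus $g-\gamma$, and together with $U$ it determines the original one. By \eqref{eq:crude}, the expected number of one-face subgraphs with parameters $(\ell,\gamma)$ is at most $6n\,C^\ell(C\ell/n)^{2\gamma}$, after increasing $C$.

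Summing over $\ell\le\min(\gamma/\eta,\eps n)$, the probability of failure is at most
\[
\sum_{\gamma\ge1}\frac{6n\gamma}{\eta}\,\Big(C'\min(\gamma/n,\eps)\Big)^{2\gamma},
\]
where $C'$ depends on $\eta$ but not on $\eps$. If $C'\eps\le\frac12$, this tends to $0$.
\end{proof}

\section{The surgery formula for short handles}\label{sec:handles}

We now compare $T_{n,g}$ with $T_{n,g-1}$. A \emph{surgery} removes from a triangulation $T'$ two vertex-disjoint discs, each with exactly two mixed boundary edges, and inserts a coloured annulus in their place. Each disc is crossed by one strand. We use two types of annuli.
\begin{itemize}
\item In the \emph{crossing} type, two strands run from one boundary to the other. The surgery merges the interfaces that met the two disc boundaries if they were distinct, and splits them if they were equal.
\item In the \emph{closed} type, a closed interface separates the two boundaries, so each strand returns to the boundary it came from.
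\end{itemize}

\begin{proposition}\label{prop:coupling}
Fix one of the two types and $\eps>0$. There is a constant $B$ such that the following holds for large $n$. Let $e_1,e_2$ be independent uniform long edges of $T_{n,g-1}$. They can be coupled with $T_{n,g}$ so that, with probability at least $1-\eps$:
\begin{enumerate}
\item[(i)] as an unrooted map, $T_{n,g}$ is obtained from $T_{n,g-1}$ by a surgery of the given type that involves at most $B$ triangles;
\item[(ii)] the strand crossing the $i$-th disc lies on the interface of $e_i$, at most $B$ steps from $e_i$.
\end{enumerate}
\end{proposition}

\subsection{A family of handles}

Take a hexagon $v_1\cdots v_6$ whose odd vertices are black and whose even vertices are white. Triangulate it by the diagonals $v_1v_3$, $v_1v_4$ and $v_4v_6$, and mark the dart from $v_1$ to $v_3$. Three parallel strands cross the hexagon, and $v_1v_3$ and $v_4v_6$ are switches.

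A word $u$ of $\ell\ge1$ peeling steps is \emph{admissible} if its black and white walks stay nonnegative. Applied along an interface from a mixed edge, such a word builds a strip that touches no earlier vertex other than the endpoints of this edge. By \eqref{eq:drift}, there are $c>0$ and finite sets $\mathcal U_\ell$ of admissible words of length $\ell$ such that
\begin{equation}\label{eq:words}
\sum_{u\in\mathcal U_\ell}\pi(u)\ge c\qquad\text{for all }\ell\ge1,
\end{equation}
where $\pi(u)$ is the product of the weights of the steps.

Fix $M$ and a type. We define an annulus $A(u)$ as follows.
\begin{itemize}
\item For the crossing type, build the strip on $v_1v_2$ and glue its last mixed edge to $v_4v_5$. The marked edge is a switch between the two crossing strands.
\item For the closed type, build the strip on $v_3v_4$ and glue its last mixed edge to $v_6v_1$. This creates a closed interface of length $\ell+2$, the \emph{core}. It is joined by a switch to the strand on each side.
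\end{itemize}
In both cases we attach a funnel to each of the four other sides of the hexagon. The two boundaries of $A(u)$ are simple and disjoint. Each has two mixed edges, with disjoint $M$-buffers. If $k_1,k_2$ are their lengths, then $k_1+k_2-4-8M$ is the total change of perimeter along $u$. The vertices of $A(u)$ are those created by $u$ and $4+8M$ others, half of which are black. Since $H\ge1$, it follows that
\begin{equation}\label{eq:weight}
C_{k_1}C_{k_2}\,\lambda^{v(A(u))}\,\omega(A(u))\ge c_M\,\pi(u),
\end{equation}
where $c_M>0$ does not depend on $u$.

Fix also $L\ge1$. A \emph{handle} of $T$ is an injective embedding in $T$, preserving colours and orientation, of some $A(u)$ with $u\in\mathcal U_\ell$ and $\ell\le L$, whose image has connected complement. Its \emph{weight} is $1/\ell$. Let $N(T)$ be the total weight of the handles of $T$.

A handle is determined by the image of its marked dart. Indeed, the word can be read step by step by following the interface from the hexagon. A step is a jump exactly when its third vertex already belongs to the strip, and the word ends when the interface returns to the hexagon.

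For each $u$, choose coloured discs $D_1(u),D_2(u)$ whose boundaries match those of $A(u)$, and which together have as many triangles as $A(u)$. By Euler's formula this asks for $v(D_1)+v(D_2)=v(A(u))+2$, which can be arranged. Mark in each disc a mixed boundary edge. Cutting out a handle and inserting these discs gives a bijection between
\begin{itemize}
\item triangulations $T$ of genus $g$ with $2n$ triangles and a handle of shape $A(u)$;
\item triangulations $T'$ of genus $g-1$ with $2n$ triangles and vertex-disjoint occurrences of $D_1(u)$ and $D_2(u)$.
\end{itemize}
Let $d_1,d_2$ be independent uniform darts of $T_{n,g-1}$, and let $E_u$ be the event that $D_1(u)$ and $D_2(u)$ occur disjointly at $d_1$ and $d_2$. For any function $\Phi\ge0$ of an unrooted triangulation with a handle, the bijection gives
\begin{equation}\label{eq:surgery}
\EE\bigg[\sum_{x\text{ of shape }A(u)}\Phi(T_{n,g},x)\bigg]
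=(6n)^2\,\frac{\tau(n,g-1)}{\tau(n,g)}\,\frac{\omega(A(u))}{\omega(D_1)\omega(D_2)}\,\EE\big[\Phi\,;E_u\big].
\end{equation}
On the right, $\Phi$ is evaluated after the surgery.

Take $\Phi=1$. By Proposition~\ref{prop:ratio}, Lemma~\ref{lem:lln} and \eqref{eq:disc}, the right side tends to $36\rho\lambda^2$ times the left side of \eqref{eq:weight}. With \eqref{eq:words} we obtain
\begin{equation}\label{eq:mean}
\lim_{n\to\infty}\EE[N(T_{n,g})]=\lim_{n\to\infty}\EE[N(T_{n,g-1})]=:J,\qquad J\ge c'_M\log L,
\end{equation}
for some $c_M'>0$.

Let $\PP^*$ be the probability measure on pairs $(T,x)$ that is proportional to the law of $T_{n,g}$ times the weight of the handle $x$. By \eqref{eq:surgery}, under $\PP^*$ and given $u$, the cut surface $(T',d_1,d_2)$ is distributed as $(T_{n,g-1},d_1,d_2)$ conditioned on $E_u$. There are finitely many words, and each $\PP(E_u)$ has a positive limit. Together with Lemma~\ref{lem:lln}, this shows that:
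\begin{equation}\label{eq:density}
\begin{minipage}{0.85\textwidth}
the law of $T'$ under $\PP^*$ has a density $\varphi_n$ with respect to that of $T_{n,g-1}$, which is bounded uniformly in $n$ and tends to $1$ in probability.
\end{minipage}
\end{equation}
The density of $T$ under $\PP^*$ is $N/\EE[N]$. Our next task is to show that it is close to $1$ as well.

\subsection{Concentration of the number of handles}

\begin{lemma}\label{lem:overlap}
For fixed $M$ and $L$, and $n$ large,
\[
\PP^*\big(N(T)\le N(T')+16M+6\big)\ge1-5\eps_M.
\]
\end{lemma}

\begin{proof}
\emph{Distant handles.} Let $y$ be a handle of $T$ at graph distance more than $r$ from $x$. It is also an embedded annulus in $T'$. If it is not a handle of $T'$, it must separate $D_1$ from $D_2$, since it does not separate $T$. Then $d_1$ or $d_2$ lies on the smaller side of a boundary cycle of $y$. This cycle has bounded length, and that side has at least $r$ vertices. By Corollary~\ref{cor:neck}, we can fix $r$ so that this has $\PP^*$-probability at most $\eps_M/2$ for large $n$. Outside this event, the distant handles have total weight at most $N(T')$.

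\emph{Nearby handles.} By Lemma~\ref{lem:lln}, given $u$, the map $T$ seen from $x$ converges locally to a triangulated cylinder $\mathbb S$. It is obtained by gluing to $A(u)$ the holes of two independent copies of $\TT$, conditioned to contain $D_1$ and $D_2$ respectively. An annulus embedded in $\mathbb S$ either separates the two ends, in which case we call it \emph{essential}, or cuts off a finite disc. So, in a coupling that realizes the local convergence, w.h.p.\ every handle of $T$ within distance $r$ of $x$ is an essential copy in $\mathbb S$ of some $A(u')$.

By Lemma~\ref{lem:arms}, with probability at least $1-4\eps_M$ the four arms leaving $A(u)$ in $\mathbb S$ are infinite and vertex-disjoint, and each meets $A(u)$ only in its buffer. On this event we bound the total weight of the essential copies $y$.

For the crossing type, two interfaces run from one end of $\mathbb S$ to the other. Each must use one of the two crossing strands of $y$, so the marked edge of $y$ is a switch between them. One of these interfaces has only $4M+2$ triangles in $A(u)$. Any switch between the two is either adjacent to one of those triangles, or is a boundary edge of $A(u)$ inside one of the two buffers of that interface. There are thus at most $8M+2$ such switches. Each carries two darts, so there are at most $16M+4$ copies $y$.

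For the closed type, the core of $x$ is joined to each end of $\mathbb S$ by a dual path that crosses one switch and then follows an infinite interface. No other closed interface meets these paths or the core. Hence the core of $x$ is the only closed interface separating the two ends, and it is also the core of $y$. It follows that $y$ has the same weight $1/\ell$ as $x$, and that its marked edge is one of at most $\ell+2$ switches. The total weight is at most $2(\ell+2)/\ell\le6$.
\end{proof}

\begin{lemma}\label{lem:conc}
For each $M$ there is $L$ such that
\[
\limsup_{n\to\infty}\ \EE\,\big|N(T_{n,g})/J-1\big|\le6\eps_M+\sqrt{14\,\eps_M}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:mean}, choose $L$ with $16M+6\le\eps_MJ$. Call a handle $x$ of $T$ \emph{good} if the associated $T'$ satisfies the inequality of Lemma~\ref{lem:overlap} and $\varphi_n(T')\le1+\eps_M$. Let $\widetilde N\le N$ be the total weight of the good handles of $T_{n,g}$. By Lemma~\ref{lem:overlap} and \eqref{eq:density}, for large $n$ we have $\EE[\widetilde N]\ge(1-6\eps_M)\EE[N]$. Moreover
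\[
\EE[\widetilde N^2]\le\EE[N]\,\EE^*\big[N(T)\,;x\text{ good}\big]\le\EE[N]\Big((1+\eps_M)\,\EE[N(T_{n,g-1})]+16M+6\Big).
\]
By \eqref{eq:mean}, $\limsup\EE[(\widetilde N/J-1)^2]\le(1+2\eps_M)-2(1-6\eps_M)+1=14\eps_M$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Take $M$ large and $L$ as in Lemma~\ref{lem:conc}, and sample $(T,x)$ under $\PP^*$. By Lemma~\ref{lem:conc} and \eqref{eq:density}, the laws of $T$ and $T'$ are as close as we wish, in total variation, to those of $T_{n,g}$ and $T_{n,g-1}$. They are related by a surgery of bounded size.

Given $T'$ and $u$, the pair $(d_1,d_2)$ is uniform among the disjoint occurrences of $D_1$ and $D_2$. The pairs that are not disjoint form a vanishing proportion, so we may treat $d_1$ and $d_2$ as independent. By Lemma~\ref{lem:arms} and \eqref{eq:long}, both are long edges with probability at least $1-2\eps_M-o(1)$.

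Condition on $d_i$ being long and put $e_i=\sigma^{j_i}d_i$, where $j_1,j_2$ are independent and uniform in $\{0,\dots,s-1\}$. The law of $e_i$ on $\LL$ is proportional to $e\mapsto\sum_{j<s}F_i(\sigma^{-j}e)$, where $F_i$ is the indicator that $D_i$ occurs. As $\EE^\infty[F_i]>0$, \eqref{eq:equi} shows that for $s$ large this law is close to uniform in total variation, with probability close to $1$. Modifying the construction on an event of probability at most $\eps$ gives the exact marginals.
\end{proof}

\section{Lengths of interfaces}\label{sec:proofs}

\subsection{Interfaces of intermediate length}\label{sec:dust}

\begin{proposition}\label{prop:dust}
Let $S_\eps$ be the number of long edges of $T_{n,g}$ whose interface has length at most $\eps n$. Then $\lim_{\eps\to0}\limsup_{n\to\infty}\EE[S_\eps]/n=0$.
\end{proposition}

The proof balances splits against merges, in the spirit of \cite{Sch05,KMU16,Pou22}. The balance forces a long interface to touch itself often, and we show that this produces too much genus.

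\begin{proof}
\emph{Step 1: isolated switches.} The two triangles of a switch form a quadrilateral with four arms. Call the switch \emph{$R$-isolated} if the first $R$ triangles of each arm avoid the quadrilateral, and no switch joins two of these triangles that lie on different arms.

Attach funnels to the four sides of such a quadrilateral and apply Lemma~\ref{lem:arms} with $4\eps_M<1$. The monochromatic side of each funnel triangle is a boundary edge with an endpoint in the buffer of that funnel, so no other arm can be adjacent to it. Therefore, with some probability $c_0>0$ under $\PP^\infty$, the triangle that follows the root is adjacent to a switch that is $R$-isolated for every $R$.

Let $Y$ be the number of $R$-isolated switches of $T_{n,g}$ that are adjacent to an interface of length at most $\eps n$. The set counted by $S_\eps$ is $\sigma$-invariant, so \eqref{eq:equi} gives, for each fixed $R$,
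\begin{equation}\label{eq:step1}
c_0\,\EE[S_\eps]\le2\,\EE[Y]+o(n).
\end{equation}

\emph{Step 2: flips.} Let $Y'$ be the number of $R$-isolated switches whose two triangles lie on one interface, at most $\eps n$ steps apart. Replacing a switch by the other diagonal of its quadrilateral is a bijection on coloured triangulations rooted at a switch. It preserves $n$, $g$, the colours and $R$-isolation. If the two triangles were on different interfaces, these are merged. So a switch counted by $Y$ is counted by $Y'$ either before or after its flip, and
\begin{equation}\label{eq:step2}
\EE[Y]\le2\,\EE[Y'].
\end{equation}

\emph{Step 3: genus.} Fix $\eta>0$, and take $\eps\le1/36$ so small that Lemma~\ref{lem:small} applies up to size $\sqrt\eps\,n$. We work on the event of that lemma. Cut every interface longer than $\sqrt\eps\,n$ into arcs with lengths between $\sqrt\eps\,n/3$ and $\sqrt\eps\,n$, and leave the others whole. If the cuts are rotated uniformly along each interface, a given stretch of at most $\eps n$ steps is cut with probability at most $3\sqrt\eps\le\frac12$. We can thus choose the cuts so that at least $Y'/2$ of the switches counted by $Y'$ have both triangles in the same piece.

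Consider a piece with $\ell$ triangles and $j\ge1$ such switches. By isolation, $\ell\ge R$. Let $\Gamma$ be the dual subgraph formed by the piece and the $j$ edges dual to these switches, which we call chords. Its genus is at most $\eta\ell$. By Euler's formula it has at least $j+1-2\eta\ell$ faces.

At most two faces of $\Gamma$ contain no chord or pass through a vertex of degree one. The boundary of any other face alternates between chords and nonempty strands. Suppose that such a face has length at most $R$, and pick one of its chords. The strand that follows this chord cannot end at a triangle of the same switch, by isolation. So the face crosses a second, different chord. If it crosses only these two, then the second switch joins two different arms of the first within $R$ steps, which again contradicts isolation. Hence the face crosses chords at least three times.

The lengths of the faces sum to at most $3\ell$, so at most $3\ell/R$ faces are longer than $R$. Altogether
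\[
j+1-2\eta\ell\le\frac{2j}3+\frac{3\ell}R+2,\qquad\text{whence}\qquad j\le\Big(6\eta+\frac{12}R\Big)\ell.
\]
The pieces contain at most $2n$ triangles in total, so $Y'\le(24\eta+48/R)n$ w.h.p. Since $Y'\le3n$, \eqref{eq:step1} and \eqref{eq:step2} give $\limsup\EE[S_\eps]/n\le4c_0^{-1}(24\eta+48/R)$. Let $R\to\infty$, and recall that $\eta$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $p_c<p<1-p_c$. Write $X(T)$ for the decreasing sequence of the interface lengths of $T$, divided by $3mn$. It belongs to the compact space of nonnegative decreasing sequences with sum at most $1/m$, on which the product topology is that of uniform convergence. Take a subsequence along which the laws of $X(T_{n,g})$ and $X(T_{n,g-1})$ converge, to $\mu$ and $\mu'$ respectively. By \eqref{eq:long} and Proposition~\ref{prop:dust}, both limits are carried by $\Omega$.

A closed surgery of bounded size changes each coordinate of $X$ by $O(1/n)$. Proposition~\ref{prop:coupling} therefore gives
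\[
\mu=\mu'.
\]
A crossing surgery merges the interfaces of $e_1$ and $e_2$ if they differ, and otherwise splits their common interface at $e_1$ and $e_2$, up to bounded changes of length. By \eqref{eq:long}, and because $\mu'$ is carried by $\Omega$, the ranks of these two interfaces converge to two independent size-biased picks. When the interfaces coincide, the distance from $e_1$ to $e_2$ along them is uniform. Proposition~\ref{prop:coupling} now gives
\[
\mu=\mu'K.
\]
So $\mu=\mu K$, and $\mu=\mathrm{PD}(1)$ by Theorem~\ref{thm:DMZZ}.

By Lemma~\ref{lem:lln} and \eqref{eq:long}, only $o(n)$ edges lie on interfaces with length in $[r_n,R_n]$. With Proposition~\ref{prop:dust} this proves the statement on intermediate lengths. For the other values of $p$, $\TT$ has no infinite interface by Proposition~\ref{prop:threshold}, and local convergence gives $\ell_1=o(n)$. \qed

\subsection{Proofs of Theorem~\ref{thm:giant} and Corollary~\ref{cor:main}}

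\begin{proof}[Proof of Theorem~\ref{thm:giant}]
Let $o$ be the root vertex of $\TT$, and define
\[
\vartheta(p)=\frac{\EE\big[\deg(o)^{-1}\,;\ o\text{ is in an infinite black cluster}\big]}{\EE[\deg(o)^{-1}]}.
\]
By Proposition~\ref{prop:threshold}, $\vartheta(p)>0$ exactly when $p>p_c$. Lemma~\ref{lem:lln}, whose proof is valid for every $p$, shows that the proportion of vertices in black clusters larger than $R$ tends to $\vartheta(p)$ as $n\to\infty$ and then $R\to\infty$. So the two largest clusters together contain a proportion at most $\vartheta(p)+o(1)$. It remains to find, for $p>p_c$, one cluster with proportion $\vartheta(p)-o(1)$.

\emph{Step 1.} Let $p_c<p<1-p_c$. We claim that all but $o(n)$ long edges have their black endpoint in one cluster. Put $\Psi(T)=\sum_{\mathcal C}(|\mathcal C|/n)^2$, the sum being over black clusters. A closed surgery of bounded size changes $\Psi$ by $O(1/n)$, because no black path crosses the core. By Proposition~\ref{prop:coupling},
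\[
\EE[\Psi(T_{n,g})]-\EE[\Psi(T_{n,g-1})]\longrightarrow0.
\]
A crossing surgery joins the clusters $\mathcal C_1,\mathcal C_2$ of the black endpoints of $e_1,e_2$. So the same difference equals
\[
2n^{-2}\,\EE\big[\,|\mathcal C_1|\,|\mathcal C_2|\,;\ \mathcal C_1\ne\mathcal C_2\big]+o(1).
\]
By Proposition~\ref{prop:dust}, each $\mathcal C_i$ is incident to at least $\eps n$ edges, with probability close to $1$ when $\eps$ is small. By local convergence, the proportion of darts starting at vertices of degree more than $D$ is small when $D$ is large. So $|\mathcal C_i|/n$ is bounded away from $0$ in probability. It follows that $\PP(\mathcal C_1\ne\mathcal C_2)\to0$. This is the claim in genus $g-1$, and the sequence $g_n$ is arbitrary.

\emph{Step 2.} Let $p>p_c$, and choose $p'\le p$ in $(p_c,1-p_c)$. Couple the two colourings monotonically. We claim that almost surely, if the $p$-black cluster of $o$ in $\TT$ is infinite, then it contains a $p'$-black vertex bordering an infinite $p'$-interface.

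Condition on a disc around the root, with both colourings, in which $o$ is joined to a boundary vertex by a $p$-black path. Peel an edge at that vertex and ask for a new $p'$-black vertex. Peel an edge at the new vertex and ask for a new $p'$-white vertex. Then ask for a funnel on the edge between these two, with $\eps_M\le\frac12$, and for an infinite arm. Each step has conditional probability at least its weight, since $H$ is increasing. So all of this happens with probability bounded below, independently of the disc. The claim follows from L\'evy's zero--one law along the filled balls around the root.

Consequently, for each $\eps>0$ there is $r$ such that w.h.p.\ a proportion at least $\vartheta(p)-\eps$ of the vertices of $T_{n,g}$ are joined, by a $p$-black path of length at most $r$, to the black endpoint of a $p'$-long edge. Here we use \eqref{eq:long} and Lemma~\ref{lem:lln}, whose proof applies equally to a pair of colourings. By local convergence, only $o(n)$ vertices are within distance $r$ of the $o(n)$ exceptional edges of Step 1. All the others lie in one $p$-black cluster.
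\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The functions $x\mapsto\sum_ix_i^2$ and $x\mapsto x_1$ are continuous on the compact space in which $X$ takes its values. Under $\mathrm{PD}(1)$ their means are $\frac12$ and the Golomb--Dickman constant. Both statements follow from Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{NCSOS13}
\small
\bibitem[ABS23]{ABS23} Y. Alimohammadi, C. Borgs and A. Saberi. Locality of random digraphs on expanders. \emph{Ann. Probab.} 51 (2023).
\bibitem[ABS04]{ABS04} N. Alon, I. Benjamini and A. Stacey. Percolation on finite graphs and isoperimetric inequalities. \emph{Ann. Probab.} 32 (2004).
\bibitem[Ang03]{Ang03} O. Angel. Growth and percolation on the uniform infinite planar triangulation. \emph{Geom. Funct. Anal.} 13 (2003).
\bibitem[BLi25]{BLi25} T. Budd and T. Lions. The tight length spectrum of large-genus random hyperbolic surfaces with many cusps. arXiv:2506.02611.
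\bibitem[Bud18]{Bud18} T. Budzinski. The hyperbolic Brownian plane. \emph{Probab. Theory Related Fields} 171 (2018).
\bibitem[BCL23]{BCL23} T. Budzinski, G. Chapuy and B. Louf. Distances and isoperimetric inequalities in random triangulations of high genus. arXiv:2311.04005.
\bibitem[BCP19]{BCP19} T. Budzinski, N. Curien and B. Petri. Universality for random surfaces in unconstrained genus. \emph{Electron. J. Combin.} 26 (2019).
\bibitem[BL21]{BL21} T. Budzinski and B. Louf. Local limits of uniform triangulations in high genus. \emph{Invent. Math.} 223 (2021).
\bibitem[Cur16]{Cur16} N. Curien. Planar stochastic hyperbolic triangulations. \emph{Probab. Theory Related Fields} 165 (2016).
\bibitem[DL22]{DL22} V. Delecroix and M. Liu. Length partition of random multicurves on large genus hyperbolic surfaces. arXiv:2202.10255.
\bibitem[DMZZ04]{DMZZ04} P. Diaconis, E. Mayer-Wolf, O. Zeitouni and M. Zerner. The Poisson--Dirichlet law is the unique invariant distribution for uniform split-merge transformations. \emph{Ann. Probab.} 32 (2004).
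\bibitem[Gam06]{Gam06} A. Gamburd. Poisson--Dirichlet distribution for random Belyi surfaces. \emph{Ann. Probab.} 34 (2006).
\bibitem[GUW11]{GUW11} C. Goldschmidt, D. Ueltschi and P. Windridge. Quantum Heisenberg models and their probabilistic representations. \emph{Contemp. Math.} 552 (2011).
\bibitem[GJ08]{GJ08} I. P. Goulden and D. M. Jackson. The KP hierarchy, branched covers, and triangulations. \emph{Adv. Math.} 219 (2008).
\bibitem[GLU12]{GLU12} S. Grosskinsky, A. Lovisolo and D. Ueltschi. Lattice permutations and Poisson--Dirichlet distribution of cycle lengths. \emph{J. Stat. Phys.} 146 (2012).
\bibitem[KMU16]{KMU16} R. Koteck\'y, P. Mi\l o\'s and D. Ueltschi. The random interchange process on the hypercube. \emph{Electron. Commun. Probab.} 21 (2016).
\bibitem[Lio26]{Lio26} T. Lions. Typical distances in high-genus triangulations. arXiv:2606.27357.
\bibitem[LL26]{LL26} T. Lions and B. Louf. Large expander subgraphs in high genus triangulations. arXiv:2602.14984.
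\bibitem[Lou22]{Lou22} B. Louf. Planarity and non-separating cycles in uniform high genus maps. \emph{Probab. Theory Related Fields} 182 (2022).
\bibitem[MP19]{MP19} M. Mirzakhani and B. Petri. Lengths of closed geodesics on random surfaces of large genus. \emph{Comment. Math. Helv.} 94 (2019).
\bibitem[NCSOS13]{NCSOS13} A. Nahum, J. T. Chalker, P. Serna, M. Ortu\~no and A. M. Somoza. Length distributions in loop soups. \emph{Phys. Rev. Lett.} 111 (2013).
\bibitem[Pou22]{Pou22} R. Poudevigne. Macroscopic cycles for the interchange and quantum Heisenberg models on random regular graphs. Preprint (2022).
\bibitem[Ray14]{Ray14} G. Ray. Geometry and percolation on half planar triangulations. \emph{Electron. J. Probab.} 19 (2014).
\bibitem[Sch05]{Sch05} O. Schramm. Compositions of random transpositions. \emph{Israel J. Math.} 147 (2005).
\end{thebibliography}

\end{document}
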